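\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\uw}{\underline{w}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{thm}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\setlist[enumerate]{label=(\roman*)}

\title{The Brezis--Nirenberg problem: non contractible domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By the theorem of Bahri and Coron the Dirichlet problem with critical Sobolev exponent has a positive solution on domains with non trivial $\Z_2$-homology. It is an old question whether it suffices that the domain be non contractible. We show that in dimensions $n\geq4$ this is so in the presence of any positive potential, and that there are then infinitely many positive solutions. In particular $-\Delta u=\lambda u+u^{\frac{n+2}{n-2}}$ has a positive solution on every non contractible domain for every $\lambda<\lambda_1$ other than zero. The pure critical equation has one on every non contractible domain of hyperbolic space.
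\end{abstract}

\begin{center}
{\it Key Words:} Critical exponent, Brezis--Nirenberg problem, acyclic domains, critical points at infinity
\end{center}

\tableofcontents

\section{Introduction}
Whether an elliptic equation with critical Sobolev exponent has a positive solution depends on the lower order terms and on the shape of the domain. If the linear term lowers the energy of a concentrating bubble, there is a minimizer, cf.\ \cite{BN}. If it does not, there is no minimizer, and on a starshaped domain there may be no solution at all by Poho\v{z}aev's identity. One then looks for a topological reason for existence.

The classical such reason is homological. In \cite{BC} a non trivial homology class of the domain gives, for every $k$, a non trivial class of critical points at infinity made of $k$ bubbles, and for large $k$ this is incompatible with the attraction between the bubbles. The argument was adapted to equations with a potential on closed manifolds in \cite{BB} and recently, in all dimensions, in \cite{CM}. For Dirichlet problems with a potential we refer to \cite{AN} in dimension three, to \cite{RRY} for hyperbolic domains of dimension $3\le n\le 5$ under a homological assumption, and to \cite{Pa} for special potentials.

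A non contractible domain in $\R^3$ has non trivial homology. From dimension four on this is false. For instance the punctured Poincar\'e sphere embeds into $\R^4$, cf.\ \cite{Ze}, and a regular neighbourhood of it in $\R^n$ has the homology of a point, but is not simply connected. On such an \emph{acyclic} domain there is no class from which the argument of \cite{BC} could start. The question whether non contractibility alone forces a solution goes back to Brezis \cite{Br}, in the first place for the equation without a potential. We answer it for every coercive potential whose minimum is not zero. The case of the zero potential remains open.

\subsection{Setting}
Let $\Omega\subset\R^n$, $n\geq4$, be smooth, bounded and connected, let $a\in C^\infty(\overline\Omega)$ and put
$$m=n-2,\qquad p=\frac{n+2}{n-2},\qquad L=-\Delta+a,\qquad d(x)=\operatorname{dist}(x,\partial\Omega).$$
We consider
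\begin{equation}\label{eq}
Lu=u^p,\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega.
\end{equation}
A solution can only exist if $L$ is coercive on $H^1_0(\Omega)$. In that case the solutions are the non zero critical points of
$$J(u)=\frac12\|u\|^2-\frac1{p+1}\int u_+^{p+1},\qquad \|u\|^2=\langle u,u\rangle,\quad\langle u,v\rangle=\int\nabla u\cdot\nabla v+auv .$$
The positive solutions of $-\Delta U=U^p$ on $\R^n$, cf.\ \cite{CGS}, and their common energy are
$$U_{x,\eps}(y)=(nm)^{\frac m4}\Big(\frac{\eps}{\eps^2+|y-x|^2}\Big)^{\frac m2}\quad\text{and}\quad S=\frac1n\int_{\R^n}U_{x,\eps}^{p+1}.$$

\subsection{Homology and homotopy}
We first recall the two classical results.

\begin{thm}[\cite{BN},\cite{Br},\cite{BC}]\label{old}
Let $n\geq4$. Then \eqref{eq} has a solution
\begin{enumerate}
\item if $L$ is coercive and $a$ is negative somewhere;
\item if $a\equiv0$ and $H_\ell(\Omega;\Z_2)\neq0$ for some $\ell\geq1$.
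\end{enumerate}
\end{thm}

Our result needs no homology, no symmetry and no condition on the size of the potential.

\begin{thm}\label{main}
Let $n\geq4$, let $\Omega$ be non contractible and let $a>0$ on $\overline\Omega$. Then \eqref{eq} has infinitely many solutions. More precisely there are solutions $u_k$ with
$$0<\operatorname{dist}(J(u_k),S\Z)\longrightarrow0\quad\text{and}\quad\|u_k\|_{L^1}\longrightarrow0\quad\text{as }k\to\infty.$$
\end{thm}

\begin{corollary}\label{cor}
Let $n\geq4$.
\begin{enumerate}
\item If $\Omega$ is non contractible and $\min_{\overline\Omega}a\neq0$, then \eqref{eq} is solvable if and only if $L$ is coercive. In particular for $\lambda\neq0$ the equation $-\Delta u=\lambda u+u^p$ has a positive Dirichlet solution if and only if $\lambda<\lambda_1(\Omega)$.
\item On every smooth, bounded, non contractible domain of hyperbolic space $\mathbb H^n$ the equation $-\Delta_{\mathbb H^n}u=u^p$ has infinitely many positive Dirichlet solutions.
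\end{enumerate}
\end{corollary}

Let us describe how we proceed. We study the energy $kS+e$ of $k$ weakly interacting bubbles for large $k$.
\begin{enumerate}
\item A non trivial homotopy class of $\Omega$ gives a family of configurations in which all centres lie on a curve. Every deformation of this family contains a configuration with separated centres and very small scales, cf.\ Section \ref{s:link}. For the latter $e$ is positive, while on the family $e$ is bounded above by a small number.
\item Since (i) lives on the space of configurations, the deformation must not leave that space. We therefore reduce $J$ to the centres and scales uniformly in $k$. A pointwise majorant bounds the error in the scale derivative of each bubble by the interactions of that same bubble, cf.\ Section \ref{s:pre}.
\item We construct an energy decreasing flow which stays where the reduction is valid, cf.\ Section \ref{s:flow}. The obstacles are clusters near $\partial\Omega$ and towers of arbitrary height.
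\item Hence there is a Palais--Smale sequence slightly above the level $kS$, and its weak limit cannot vanish, cf.\ Section \ref{s:end}.
\end{enumerate}

Several ingredients are known. The number of bubbles was used as a large parameter in symmetric situations by Wei and Yan \cite{WY}. The work closest to ours is that of Yang and Zhang \cite{YZ} on the Neumann problem for $n\geq7$, see also \cite{Neu} for $n\geq4$. It contains a reduction uniform in $k$, the energy level $k^{-n/(n-4)}$ of $k$ bubbles on a line, faster rates of dilation for smaller bubbles, and the control of $\sum\eps_i^2$ by the energy along a flow. Chen and Ma \cite{CM} intersect bubbles on curves of bounded length with separated configurations, by means of a mod two cycle on a closed manifold. Pseudo gradients which move the scales with weights increasing along their order are from \cite{Ba} and \cite[Section 4]{Ma}. Distinguishing solutions by their energy modulo that of one bubble is an idea of Devillanova and Solimini \cite{DS}, see also \cite{Zh}. What we add is the homotopical linking, the majorant and the treatment of the Dirichlet boundary.

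From now on $a>0$ on $\overline\Omega$ and $\Omega$ is non contractible. Constants $c,C>0$, and those implicit in $\lesssim$, $\simeq$ and $O(\cdot)$, do \emph{not} depend on $k$, unless we say so.

\section{Linking at infinity}\label{s:link}
For $k\geq3$ let $\mathcal Q=(\Omega\times(0,\infty))^k$. For $q=(x_i,\eps_i)_{i}\in\mathcal Q$ put
$$N(q)=\sum_i\eps_i^2 .$$
Fix $r_0>0$ such that the inclusion of $\Omega$ into its $r_0$-neighbourhood $\Omega'$ is a homotopy equivalence. By Whitehead's theorem there is a least $\ell\geq1$ with $\pi_\ell(\Omega,x_0)\neq0$. With $I=[0,1]$ fix a smooth map
$$\iota:(I^\ell,\partial I^\ell)\longrightarrow(\Omega,x_0)$$
representing a non trivial class.

\begin{definition}\label{family}
For $0<\eps_-<\eps_+$ let $\mathcal C'=I^{k-2}\times[\eps_-,\eps_+]$ and $\mathcal C=I^\ell\times\mathcal C'$. For $(y,t)\in I^{\ell-1}\times I$ and $(t_3,\dots,t_k,\eps)\in\mathcal C'$ define $q_0:\mathcal C\to\mathcal Q$ by
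$$x_1=x_0,\qquad x_2=\iota(y,t),\qquad x_i=\iota(y,t_it)\ \text{ for }i\geq3,\qquad\eps_1=\dots=\eps_k=\eps.$$
\end{definition}

Note that at each point of $\partial\mathcal C$ either two centres coincide or $\eps=\eps_\pm$.

\begin{lemma}\label{link}
Let $k\eps_-^2<\nu_*<k\eps_+^2$ and let $q_1:\mathcal C\to\mathcal Q$ be continuous with $q_1=q_0$ on $\partial\mathcal C$. Then at some point of $q_1(\mathcal C)$
\begin{equation}\label{sep}
N=\nu_*\quad\text{and}\quad|x_i-x_j|\geq r_0/k\ \text{ for all }i\neq j.
\end{equation}
\end{lemma}

\begin{proof}
We regard the $x_i$ and $N$ as functions on $\mathcal C$ via $q_1$ and consider $Y=(Y_3,\dots,Y_{k+1}):\mathcal C\to\R^{k-1}$,
$$Y_i=|x_i-x_1|-\frac{i-2}{k-1}|x_2-x_1|\ \text{ for }3\le i\le k,\qquad Y_{k+1}=N-\nu_* .$$
At a zero of $Y$ any two of the numbers $|x_i-x_1|$, $1\le i\le k$, differ by at least $|x_2-x_1|/k$. So we suppose that $|x_2-x_1|<r_0$ on $\{Y=0\}$ and look for a contradiction.

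We have $Y_i\le0$ for $t_i=0$ and $Y_i\geq0$ for $t_i=1$, and $Y_{k+1}$ has the corresponding signs for $\eps=\eps_\mp$. Approximate $Y$ uniformly by a smooth $\tilde Y$ for which these inequalities are strict and for which $0$ is a regular value on $\mathcal C$ and on its faces. By compactness we may assume $|x_2-x_1|<r_0$ on $\Sigma=\{\tilde Y=0\}$. The set $\Sigma$ is a compact oriented $\ell$-manifold with boundary in $\partial I^\ell\times\mathcal C'$. Due to the signs $\tilde Y$ has degree one on each slice $\{pt\}\times\mathcal C'$. Hence the projection $\pi:(\Sigma,\partial\Sigma)\to(I^\ell,\partial I^\ell)$ has degree $\pm1$.

Both $x_1$ and $x_2$ map $(\mathcal C,\partial I^\ell\times\mathcal C')$ to $(\Omega,x_0)$. Contracting $\mathcal C'$ to a point of $\partial\mathcal C'$ we see that $x_1$ is homotopic to the constant map and $x_2$ to $\iota\circ\pi$. On $\Sigma$ the segments from $x_1$ to $x_2$ lie in $\Omega'$. Therefore
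$$\iota\circ\pi:(\Sigma,\partial\Sigma)\longrightarrow(\Omega',x_0)$$
is null homotopic. If $\ell=1$, then $\Sigma$ contains an arc joining $\pi=0$ to $\pi=1$, so $\iota$ is null homotopic. If $\ell\geq2$, then the class of $\iota$ in $H_\ell(\Omega',x_0;\Z)$ vanishes, and $\iota$ is null homotopic by the Hurewicz theorem. Both contradict the choice of $\iota$.
\end{proof}

\section{Preliminaries}\label{s:pre}
We will use the following consequence of the global compactness theorem.

\begin{proposition}\label{struwe}
Let $0\le u_j\in H^1_0(\Omega)$ with $J(u_j)\to c$ and $J'(u_j)\to0$. Then a subsequence converges weakly to a critical point $u\geq0$ of $J$ with $c-J(u)\in S\Z$.
\end{proposition}
\begin{proof}
Cf.\ \cite{St} together with \cite{CGS}. The term $au$ is compact and does not affect the bubbles.
\end{proof}

\subsection{Potentials}
Let $\Gamma$ be the Newtonian kernel and $G\le\Gamma$ the Dirichlet Green's function of $L$. We also write $G$ for the operator $L^{-1}$. Then, cf.\ \cite{Zhao},\cite{CFZ},
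\begin{gather}
G(x,y)\simeq|x-y|^{-m}\min\Big\{1,\frac{d(x)d(y)}{|x-y|^2}\Big\},\label{G1}\\
G(x,z)G(z,y)\lesssim(|x-z|^{-m}+|z-y|^{-m})\,G(x,y),\label{G2}
\end{gather}
and by the interior gradient estimate
\begin{equation}\label{G3}
|\nabla_xG(x,y)|\lesssim G(x,y)/\min\{|x-y|,d(x)\}.
\end{equation}
We call a continuous $v\in H_0^1(\Omega)$ a \emph{Green potential} if $Lv\geq0$ as a measure. Sums and minima of Green potentials are Green potentials, and so is $\min\{v,w+c\}$ for $c\geq0$. On Green potentials $\langle v,w\rangle=\int v\,Lw$ is monotone in both arguments. For $b\geq0$ let
$$\|b\|_{\mathcal K}=\sup_y\int b(z)|z-y|^{-m}dz .$$
Then $\|U_{x,\eps}^{p-1}\|_{\mathcal K}\lesssim1$, and the part of $U_{x,\eps}^{p-1}$ outside $B(x,R\eps)$ has norm $O(R^{-2})$.

\begin{lemma}\label{pot}
For Green potentials $v,w$ and $b\geq0$ we have
\begin{enumerate}
\item $G(bv)\lesssim\|b\|_{\mathcal K}\,v$ and $\int bvw\lesssim\|b\|_{\mathcal K}\langle v,w\rangle$;
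\item $G(v^p)\lesssim\|v\|^{p-1}v$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim in (i) follows from \eqref{G2} and $v=G(Lv)$, the second by integrating the first against $Lw$. For (ii), an inequality of the type studied in \cite{KV}, let $w=Gh$ with $0\le h\in C_c^\infty(\Omega)$. By Sobolev's inequality and monotonicity
$$\int_{\{w>tv\}}v^{p+1}\lesssim\|\min\{v,w/t\}\|^{p+1}\le\min\{\|v\|^2,\langle v,w\rangle/t\}^{\frac{p+1}2}.$$
Integration over $t>0$ gives $\int hG(v^p)=\int v^pw\lesssim\|v\|^{p-1}\langle v,w\rangle=\|v\|^{p-1}\int hv$.
\end{proof}

\subsection{Bubbles}
For $(x,\eps)\in\Omega\times(0,\infty)$ let $U=U_{x,\eps}$, $d=d(x)$, $r=|\cdot-x|$ and $B=B(x,d/4)$. We put
$$s=(\eps/d)^m,\qquad f=U^p1_B,\qquad w=Gf,\qquad\theta=U-w\geq0,\qquad\sigma=\int_{\R^n}U^p\theta,$$
where $w=0$ outside $\Omega$. With a standard cut-off function $1_{\frac12B}\le\chi\le1_B$ let
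$$\zeta=\frac{m\eps^2}{\eps^2+r^2}U\simeq(\eps+r)^2U^p\qquad\text{and}\qquad z=\frac m2w-\chi\zeta .$$
The function $z$ replaces $\eps\partial_\eps U=\frac m2U-\zeta$. The linearized equation for the latter reads
\begin{equation}\label{zeta}
\Delta\zeta=2U^p-pU^{p-1}\zeta .
\end{equation}
We always assume $s$ to be small, and $o(1)$ refers in this section to $s\to0$. Note that $\int_BU^2\simeq\eps^2$ for $n\geq5$ and $\int_BU^2\simeq\eps^2\log(d/\eps)$ for $n=4$.

\begin{lemma}\label{one}
We have $w\simeq U$ on $2B$ and $w\simeq\eps^{m/2}G(x,\cdot)$ on $\Omega\setminus B$. Moreover
\begin{enumerate}
\item $\sigma\simeq s+\int_BU^2$, \ $\int aw^2\le\sigma$ \ and \ $\theta\lesssim\sigma\eps^{-m/2}$;
\item $\sigma\le(1+o(1))c_0a(x)\eps^2+Cs$ for $n\geq5$, where $c_0=\int U_{0,1}^2$;
\item every Green potential $v$ satisfies $\langle v,w\rangle w\lesssim v$, and for $\eps\le\rho\le d/4$ its average over $B(x,\rho)$ is $O(\eps^{-m/2}\langle v,w\rangle)$.
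\end{enumerate}
\end{lemma}
\begin{proof}
The first statement follows from \eqref{G1}. With the Green's function $G_0$ of $-\Delta$ we have
$$\theta=\Gamma*(U^p-f)+(\Gamma*f-G_0f)+G_0(aw).$$
All three terms are non negative. The first two are $O(\eps^{m/2}d^{-m})$, and the second is $\simeq\eps^{m/2}d^{-m}$ on $B$, since $\Gamma-G_0\simeq d^{-m}$ on $B\times B$. As $w\lesssim U\min\{1,d/r\}$, the third is $O(\eps^{-m/2}\int_BU^2)$. Finally
$$\int aw^2\le\int U^pG_0(aw)\le\int_\Omega aU^2 .$$
This proves (i) and (ii).

For (iii) it suffices to consider $v=G(\cdot,y)$, with $w(y)$ in place of $\langle v,w\rangle$. Then the bound on the averages follows from \eqref{G1}. Given $y,y'$ choose $x'\in B(x,\eps)$ at distance at least $\eps/4$ from both. As $w\lesssim\eps^{m/2}G(x',\cdot)$, we get $w(y)w(y')\lesssim G(y,y')$ from \eqref{G2}.
\end{proof}

Fix $C_0$ such that $H=C_0\sigma\eps^{-m/2}$ bounds $\theta$ everywhere and $U$ outside $\frac12B$, and let $\uw=\min\{w,H\}$.

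\begin{lemma}\label{onetwo}
We have $|z|\lesssim w$ and $|f-w^p|+|Lz-pw^{p-1}z|\lesssim w^{p-1}\uw$. Up to $O(\sigma^{1+1/m})$
$$J(w)=S+\frac\sigma2\qquad\text{and}\qquad J'(w)z=\frac m2\sigma-(1+o(1))c_1a(x)\eps^2,$$
where $c_1=c_1(n)>0$, and $c_1=(\frac m2-1)c_0$ for $n\geq5$.
\end{lemma}
\begin{proof}
Outside $\frac12B$ we have $\uw=w$, and all terms in the two residuals are $O(w^p)$. On $\frac12B$ the residuals are $O(U^{p-1}\theta+\zeta)$ by \eqref{zeta} and $\frac m2+2=\frac{pm}2$. There $\theta+(\eps+r)^2U\lesssim\min\{U,H\}\simeq\uw$, because $\sigma\gtrsim\eps^2$.

Next, from $\theta\le\min\{U,H\}$ we obtain
$$\int U^{p-1}\theta^2+\int_{\R^n\setminus\frac12B}U^{p+1}\lesssim H^{1+\frac1m}\int U^{p-\frac1m}\lesssim\sigma^{1+\frac1m}.$$
Up to this error $\int fw=nS-\sigma$ and $\int w^{p+1}=nS-(p+1)\sigma$, which gives $J(w)$ and $J'(w)w=p\sigma$. Up to the same error, by \eqref{zeta} and since $\Delta\theta=-aw$ on $B$,
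$$J'(w)(\chi\zeta)=\int p\chi U^{p-1}\theta\zeta=\int\chi\theta(2U^p-\Delta\zeta)=2\sigma+\int a\chi\zeta w .$$
By dominated convergence the last integral is $(1+o(1))a(x)\int\zeta U$, and $\int\zeta U=c_1\eps^2$ defines $c_1$. For $n\geq5$ differentiating $\int U^2=c_0\eps^2$ gives its value.
\end{proof}

For $q\in\mathcal Q$ we attach an index $i$ to all these quantities. For $i\neq j$ let
$$E_{ij}=\langle w_i,w_j\rangle,\qquad T_{ij}=\frac1m\int f_j\chi_i\zeta_i,\qquad M_{ij}=\eps_i+\eps_j+|x_i-x_j|,\qquad\eps_{ij}=\Big(\frac{\eps_i\eps_j}{M_{ij}^2}\Big)^{\frac m2}.$$
The term $T_{ij}$ only matters if the bubble $j$ sits on top of the bubble $i$.

\begin{lemma}\label{pair}
\begin{enumerate}
\item $E_{ij}\lesssim\eps_{ij}$, and $E_{ij}\simeq\eps_{ij}$ if $M_{ij}\lesssim\min\{d_i,d_j\}$;
\item $0\le T_{ij}\le(1+C\sigma_i^{2/m})E_{ij}$;
\item if $T_{ij}\neq0$, then $d_i\simeq d_j$, $E_{ij}\simeq\eps_{ij}$ and $T_{ij}\lesssim E_{ij}\,\eps_i/M_{ij}$.
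\end{enumerate}
\end{lemma}
\begin{proof}
We use the elementary estimate $\int U_j^p(\eps_i+r_i)^{-\alpha}\lesssim\eps_j^{m/2}M_{ij}^{-\alpha}$ for $0<\alpha<n$. With $\alpha=m$ it gives $E_{ij}\lesssim\eps_{ij}$, and with $\alpha=m+1$ it gives $T_{ij}\lesssim\eps_{ij}\eps_i/M_{ij}$. The lower bound in (i) follows from \eqref{G1} on $B(x_i,\eps_i)\times B(x_j,\eps_j)$. If $T_{ij}\neq0$, then $B_i$ meets $B_j$, so $M_{ij}\lesssim d_i\simeq d_j$, whence (iii). Finally $\theta/U\lesssim\min\{1,\sigma(1+r/\eps)^m\}\le\sigma^{2/m}(1+r/\eps)^2$. So $\zeta/m\le w+C\sigma^{2/m}U$, and (ii) follows.
\end{proof}

\subsection{Reduction}
Let
$$E_i=\sum_{j\neq i}E_{ij},\qquad\tau_i=\sigma_i+E_i,\qquad E=\sum_iE_i,\qquad\bar\sigma=\sum_i\sigma_i,\qquad\delta=\bar\sigma+E,\qquad\gamma=\frac1{2m}.$$
For a small $\delta_0>0$ independent of $k$ we work on the open set
$$\mathcal U=\{q\in\mathcal Q:\ \delta<\delta_0\ \text{ and }\ \max_is_i<\delta_0\}.$$
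The approximate solution and the majorant for its correction are
$$W=\sum_iw_i\qquad\text{and}\qquad\Phi=\sum_i\Phi_i,\quad\text{where }\ \Phi_i=\min\{w_i,V_i+H_i\},\quad V_i=W-w_i .$$
Let $F=LW=\sum_if_i$, and partition $\Omega$ into measurable sets $\Omega_i$ on which $w_i=\max_jw_j$. The errors seen by the bubble $i$ will be expressed through
$$v_i=V_i+\Phi,\qquad b_i=w_i^{p-1}\min\{1,\Phi/w_i\}^{\frac1m},\qquad R_i=W^{p-1}\Phi\,1_{\Omega\setminus\Omega_i}+b_iv_i+\Phi^p .$$

\begin{lemma}\label{major}
On $\mathcal U$ the following holds for every $i$.
\begin{enumerate}
\item $\sum_j\uw_j\le\Phi\le W$, \ $\sum_j\tau_jw_j\lesssim\Phi$, \ $V_i\le\Phi$ on $\Omega_i$, \ $\langle v_i,w_i\rangle\lesssim\tau_i$ \ and \ $\|\Phi\|^2\lesssim\delta$.
\item $\|b_i\|_{\mathcal K}\lesssim\delta^\gamma$, \ $G(W^{p-1}\Phi)\lesssim\delta^\gamma W$, \ $GR_i\lesssim\delta^\gamma v_i$ \ and \ $\int R_iw_i\lesssim\delta^\gamma\tau_i$.
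\item If $|u-W|\le K\Phi$, then with constants depending on $K$
\begin{gather}
|u_+^{p-1}-w_i^{p-1}|\,\Phi\lesssim R_i,\label{P1}\\
u_+^p=w_i^p+pw_i^{p-1}(u-w_i)+\sum_{j\neq i}f_j+O(R_i),\label{P2}\\
|u_+^p-F|\lesssim W^{p-1}\Phi,\qquad G|u_+^p-F|\lesssim v_i,\qquad\int|u_+^p-F|\,w_i\lesssim\tau_i.\label{P3}
\end{gather}
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $\uw_j\le\Phi_j\le w_j$, and $\tau_jw_j\lesssim\Phi_j$ by Lemma \ref{one} (iii) applied to $V_j$. On $\Omega_i$ we have $w_j\le w_i\le V_j$ and hence $\Phi_j=w_j$ for all $j\neq i$. The last two claims follow from monotonicity and $\langle\Phi_i,w_i\rangle\le\int f_i(V_i+H_i)\lesssim\tau_i$.

(ii) We have $b_i\le U_i^{p-1-1/m}\Phi^{1/m}$. For $\frac1t=1-\frac1{2n}$ the $L^t$-norm of $U_i^{p-1-1/m}|\cdot-y|^{-m}$ is bounded uniformly in $y$ and $\eps_i$. So H\"older's and Sobolev's inequalities give $\|b_i\|_{\mathcal K}\lesssim\|\Phi\|^{1/m}\lesssim\delta^\gamma$. On $\Omega_j$ we have $W\le w_j+\Phi$. Distinguishing whether $\Phi\le\delta^{1/4}w_j$ or not, we find
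$$W^{p-1}\Phi\lesssim\delta^{\frac14}w_j^p+\delta^{-\frac{p-1}4}\Phi^p\quad\text{on }\Omega_j .$$
By Lemma \ref{pot} we have $G(w_j^p)\lesssim w_j$, $G(\Phi^p)\lesssim\delta^{(p-1)/2}\Phi$ and $G(b_iv_i)\lesssim\delta^\gamma v_i$. Summing over all $j$, or over $j\neq i$, gives the two pointwise bounds. Finally $\int R_iw_i=\int f_i\,GR_i$.

(iii) On $\Omega_j$ we have $|u-w_j|\lesssim\Phi$ and $\sum_{l\neq j}(f_l+w_l^p)\lesssim V_j^p\le\Phi^p$. With Lemma \ref{onetwo} this gives the first bound in \eqref{P3}. On $\Omega_i$ both \eqref{P1} and \eqref{P2} follow from Taylor's formula where $|u-w_i|\le w_i/2$, and from $w_i\lesssim\Phi$ elsewhere. Outside $\Omega_i$ the bound \eqref{P1} is clear. There $w_i\le\Phi$, so $w_i^{p-1}|u-w_i|\lesssim b_iv_i$, and \eqref{P2} follows from the first bound in \eqref{P3}. By \eqref{P2} and Lemma \ref{onetwo} we have $|u_+^p-F|\lesssim w_i^{p-1}v_i+R_i$, which gives the rest of \eqref{P3}.
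\end{proof}

Let $D^0=\eps\partial_\eps$ and $D^\alpha=\eps\partial_{x^\alpha}$ for $1\le\alpha\le n$. The functions $\psi^\alpha=D^\alpha U_{x,\eps}|_{(0,1)}$ span the kernel of $\Delta+pU_{0,1}^{p-1}$ in $\dot H^1(\R^n)$, cf.\ \cite{Rey},\cite{BE}. Fix $Z^\alpha\in C_c^\infty(B(0,1))$ such that $\int Z^\alpha\psi^\beta$ is the identity matrix, and let
$$Z_i^\alpha=\eps_i^{-\frac{n+2}2}Z^\alpha\Big(\frac{\cdot-x_i}{\eps_i}\Big),\quad\text{so that}\quad|Z_i^\alpha|+|D_i^\beta Z_i^\alpha|\lesssim f_i .$$
For continuous functions and for vectors $c=(c_i^\alpha)$ we use the norms
$$\|\varphi\|_*=\sup_\Omega|\varphi|/\Phi\qquad\text{and}\qquad|c|_*=\max_{i,\alpha}|c_i^\alpha|/\tau_i .$$

\begin{lemma}\label{linear}
For $\delta_0$ small and $q\in\mathcal U$ the system
$$\varphi-pG(W^{p-1}\varphi)-\sum_{i,\alpha}c_i^\alpha GZ_i^\alpha=g,\qquad\int Z_i^\alpha\varphi=l_i^\alpha$$
is uniquely solvable for $\|g\|_*<\infty$, and $\|\varphi\|_*+|c|_*\lesssim\|g\|_*+|l|_*$.
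\end{lemma}
\begin{proof}
For fixed $q$ the function $\Phi$ is comparable to $d(\cdot)$, so the operator is a compact perturbation of the identity. Hence it suffices to prove the estimate. Suppose that along a sequence, with arbitrary $k$,
$$\delta\to0,\qquad\|\varphi\|_*+|c|_*=1,\qquad\|g\|_*+|l|_*\to0 .$$
Choose any sequence of indices $i$. By \eqref{P1}, Lemma \ref{major} (ii) and $\sum_{j\neq i}\tau_jw_j\le\delta V_i$ we have, uniformly on $\Omega$,
\begin{equation}\label{loc}
\varphi=pG(w_i^{p-1}\varphi)+\sum_\alpha c_i^\alpha GZ_i^\alpha+o(1)v_i .
\end{equation}
Let $\tilde\varphi=\tau_i^{-1}\eps_i^{m/2}\varphi(x_i+\eps_i\,\cdot)$ and define $\tilde v$ from $v_i$ in the same way. Then $|\tilde\varphi|\le\tilde v$, and by Lemma \ref{one} (iii) the averages of $\tilde v$ over $B(0,R)$ are bounded for $1\le R\le d_i/(4\eps_i)$.

The part of $w_i^{p-1}\varphi$ outside $B(x_i,R\eps_i)$ contributes $O(R^{-2})v_i$ to \eqref{loc}. The remaining part is bounded in $L^1$ after rescaling, and the rescaled Green's functions tend to $\Gamma$. So along a subsequence $c_i^\alpha/\tau_i\to\bar c^\alpha$ and $\tilde\varphi\to\bar\varphi$ in $L^1_{loc}(\R^n)$, where
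$$\bar\varphi=\Gamma*\Big(pU_{0,1}^{p-1}\bar\varphi+\sum_\alpha\bar c^\alpha Z^\alpha\Big),\qquad\int Z^\alpha\bar\varphi=0 .$$
As $|\bar\varphi|$ has bounded averages over the balls $B(0,R)$, $R\geq1$, elliptic estimates show that $\bar\varphi$ is bounded. Iterating the integral equation gives $\bar\varphi=O(|y|^{-m})$ and $\bar\varphi\in\dot H^1$. Testing with $\psi^\alpha$ gives $\bar c^\alpha=0$. So $\bar\varphi$ is a combination of the $\psi^\alpha$, and therefore zero.

Since $v_i\gtrsim\tau_iw_i$, the quotient $|\tilde\varphi|/\tilde v\le1$ tends to zero locally in measure. Hence $\|w_i^{p-1}|\varphi|/v_i\|_{\mathcal K}\to0$, and \eqref{loc} with Lemma \ref{pot} (i) gives $\varphi=o(1)v_i$. Thus $\varphi=o(1)\Phi$ on $\Omega_i$ and $c_i^\alpha=o(\tau_i)$. As the indices were arbitrary, this is a contradiction.
\end{proof}

\begin{proposition}\label{red}
For $\delta_0$ small there is a $C^1$ map $\mathcal U\ni q\mapsto(u,c)\in C^1(\overline\Omega)\times\R^{k(n+1)}$ with
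\begin{equation}\label{proj}
Lu=u^p+\sum_{i,\alpha}c_i^\alpha Z_i^\alpha,\qquad u|_{\partial\Omega}=0,\qquad\int Z_i^\alpha(u-U_i)=0 .
\end{equation}
Moreover $|c_i^\alpha|\lesssim\tau_i$, and $\varphi=u-W$ satisfies
\begin{equation}\label{phi}
|\varphi|\lesssim\Phi,\qquad|\varphi|\lesssim\delta^\gamma W,\qquad\int|L\varphi|\,w_i\lesssim\tau_i,\qquad\|\varphi\|^2\lesssim\delta^{1+\gamma}.
\end{equation}
In particular $W/2\le u\le2W$.
\end{proposition}
\begin{proof}
With $u_+^p$ in place of $u^p$, \eqref{proj} is the system of Lemma \ref{linear} with
$$g=G(W^p-F)+G\big((W+\varphi)_+^p-W^p-pW^{p-1}\varphi\big),\qquad l_i^\alpha=\int Z_i^\alpha(\theta_i-V_i)=O(\tau_i).$$
Recall that $v_i\le2\Phi$ on $\Omega_i$. So by \eqref{P3} the first term of $g$ is bounded in $\|\cdot\|_*$. By \eqref{P1} the second has Lipschitz constant $C(K)\delta^\gamma$ on $\{\|\varphi\|_*\le K\}$. We choose $K$ large and then $\delta_0$ small. The contraction principle gives a unique solution in this ball, and it satisfies $\|\varphi\|_*+|c|_*\le K/2$.

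Since $L\varphi=u_+^p-F+\sum c_j^\alpha Z_j^\alpha$, the second and third bound in \eqref{phi} follow from \eqref{P3} and Lemma \ref{major} (ii). Together they give the fourth.

The equations \eqref{proj} are of class $C^1$ in $(u,c,q)$, and their linearization in $(u,c)$ is invertible by Lemma \ref{linear} and \eqref{P1}. The quotients $W/d(\cdot)$ and $\Phi/d(\cdot)$ depend continuously on $q$ in the supremum norm. So the branch given by the implicit function theorem stays in the ball of uniqueness.
\end{proof}

\subsection{Expansions}
We call $e(q)=J(u)-kS$ the reduced energy.

\begin{lemma}\label{exp}
On $\mathcal U$ we have $D_i^\alpha e=c_i^\alpha+O(\tau_i\max_\beta|c_i^\beta|)$ and
\begin{gather}
e=\tfrac12(\bar\sigma-E)+O(\delta^{1+\gamma}),\label{energy}\\
\eps_i\partial_{\eps_i}e=\frac m2(\sigma_i-E_i)+m\sum_{j\neq i}T_{ij}-(1+o(1))c_1a(x_i)\eps_i^2+O(\delta^\gamma\tau_i).\label{scale}
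\end{gather}
\end{lemma}
\begin{proof}
Since $w_i^{p-1}\uw_i\le b_iw_i$, Lemmata \ref{pot}, \ref{onetwo} and \ref{major} give
\begin{equation}\label{res}
\int\big(|f_i-w_i^p|+|Lz_i-pw_i^{p-1}z_i|\big)v_i\lesssim\delta^\gamma\tau_i .
\end{equation}
From this and \eqref{P2} we obtain $\int W^pw_i=\int w_i^{p+1}+(p+1)E_i+O(\delta^\gamma\tau_i)$. As $\|W\|^2=\sum\|w_i\|^2+E$, it follows that $J(W)=\sum J(w_i)-E/2+O(\delta^{1+\gamma})$. By \eqref{P3} and \eqref{phi}
$$J(u)-J(W)=\frac12\|\varphi\|^2+\int_0^1\!\!\int\big(F-(W+t\varphi)^p\big)\varphi\,dt=O(\delta^{1+\gamma}).$$
So \eqref{energy} follows from Lemma \ref{onetwo}.

The numbers $\int Z_j^\beta u=\int Z^\beta U_{0,1}$ do not depend on $q$. Hence
\begin{equation}\label{de}
D_i^\alpha e=\sum_{j,\beta}c_j^\beta\int Z_j^\beta D_i^\alpha u=-\sum_\beta c_i^\beta\int u\,D_i^\alpha Z_i^\beta .
\end{equation}
With $U_i$ in place of $u$ the right hand side equals $c_i^\alpha$, and $\int f_i|u-U_i|\lesssim\tau_i$. This is the first claim.

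Testing \eqref{proj} with $z_i$ gives $J'(u)z_i=c_i^0+O(\delta\tau_i)$. On the other hand by \eqref{P2}
$$J'(u)z_i=J'(w_i)z_i+\int(u-w_i)(Lz_i-pw_i^{p-1}z_i)-\sum_{j\neq i}\int f_jz_i+O(\delta^\gamma\tau_i).$$
Here $|u-w_i|\lesssim v_i$ and $\int f_jz_i=\frac m2E_{ij}-mT_{ij}$. Now \eqref{scale} follows from \eqref{res} and Lemma \ref{onetwo}.
\end{proof}

We turn to the centres. Fix a smooth vector field $X$ on $\overline\Omega$ which equals $\nabla d$ near $\partial\Omega$, is a non negative multiple of $\nabla d$ in a collar where $d$ is smooth, and vanishes elsewhere.

\begin{lemma}\label{inward}
On $\mathcal U$ we have
$\displaystyle\ \sum_iX(x_i)\cdot\nabla_{x_i}e\le-c\sum_i\frac{s_i}{d_i}+C\delta$.
\end{lemma}
\begin{proof}
By \eqref{de} the left hand side equals $-\sum c_i^\alpha\int Z_i^\alpha X(x_i)\cdot\nabla u$. Replacing $X(x_i)$ by $X$ costs $O(\delta)$, because $|\dv(Z_i^\alpha(X-X(x_i)))|\lesssim f_i$. By \eqref{proj} and the Rellich--Poho\v{z}aev identity the result is
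$$-\int(Lu-u^p)X\cdot\nabla u=-\frac12\int_{\partial\Omega}|\nabla u|^2-\int\Big(\Xi\nabla u\cdot\nabla u+\frac{\dv X}{p+1}u^{p+1}-\frac{\dv(aX)}2u^2\Big),$$
where $\Xi$ is the symmetric part of $DX-\frac12(\dv X)\,\mathrm{Id}$. From $u\geq W/2$ and \eqref{G1} we get $|\nabla u|\gtrsim\sum_i\eps_i^{m/2}d_ir_i^{-n}$ on $\partial\Omega$, hence $\int_{\partial\Omega}|\nabla u|^2\gtrsim\sum_is_i/d_i$. It remains to show that the last integral is $O(\delta)$.

First $\int u^2\lesssim\delta$, by Lemma \ref{one} (i) and Lemma \ref{pot} (i) with $b=1$. On $\Omega_i$ we have $|u^{p+1}-\sum_jw_j^{p+1}|\lesssim w_i^p\Phi+\Phi^{p+1}$, and the total integral of these bounds is $O(\delta)$. Also $\int(U_i^{p+1}-w_i^{p+1})\lesssim\sigma_i$. By Taylor's formula and the symmetry of $U_i$ we find
\begin{equation}\label{Q1}
\int\frac{\dv X}{p+1}u^{p+1}=\frac m2S\sum_i\dv X(x_i)+O(\delta).
\end{equation}

For the gradient term we use
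\begin{equation}\label{conv}
\int_{B_i}\eps_i^{m/2}(\eps_i+r_i)^{1-n}\,|\nabla G(\cdot,y)|\lesssim w_i(y).
\end{equation}
Indeed by \eqref{G3} we have on $B_i$ that $|\nabla G(\cdot,y)|\lesssim|\cdot-y|^{1-n}$ for $y\in2B_i$, and $|\nabla G(\cdot,y)|\lesssim G(x_i,y)/d_i$ otherwise. Note that $|\nabla w_i|+|\nabla U_i|\lesssim\eps_i^{m/2}(\eps_i+r_i)^{1-n}$ on $B_i$.

Write $u=\sum_i\hat w_i+\tilde u$ with $\hat w_i=w_i-\uw_i$ and $\tilde u=\varphi+\sum_i\uw_i$. Then $\hat w_i$ is supported in $B_i$, $|\nabla\hat w_i||\nabla\uw_i|=0$ almost everywhere, and $\|\tilde u\|\le\|\varphi\|+\|\Phi\|\lesssim\delta^{1/2}$. By \eqref{conv} and \eqref{phi} the mixed terms in $\int\Xi\nabla u\cdot\nabla u$ are bounded by a multiple of
$$\sum_i\int_{B_i}|\nabla w_i|\Big(|\nabla\varphi|+\sum_{j\neq i}|\nabla w_j|\Big)\lesssim\sum_i\int w_i\Big(|L\varphi|+\sum_{j\neq i}f_j\Big)\lesssim\delta .$$
In the diagonal terms we may replace $\hat w_i$ on $B_i$ by $w_i$, as $\|\uw_i\|^2\le\int f_iH_i\lesssim\sigma_i$. We may then replace $w_i$ by $U_i$. Indeed $0\le\theta_i\le H_i$ and $|\Delta\theta_i|\lesssim U_i+U_i^p-f_i$ on $2B_i$, so the interior gradient estimate gives
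$$\int_{B_i}\eps_i^{m/2}(\eps_i+r_i)^{1-n}|\nabla\theta_i|\lesssim\eps_i^{m/2}H_i+\int_{2B_i}U_i|\Delta\theta_i|\lesssim\sigma_i .$$
Finally $\int_{B_i}r_i^2|\nabla U_i|^2\lesssim\sigma_i$, $\int_{B_i}|\nabla U_i|^2=nS+O(s_i)$ and $\operatorname{tr}\Xi=-\frac m2\dv X$. By symmetry we conclude
$$\int\Xi\nabla u\cdot\nabla u=-\frac m2S\sum_i\dv X(x_i)+O(\delta),$$
and the principal term cancels that of \eqref{Q1}.
\end{proof}

\section{Flow construction}\label{s:flow}
In the sequel $k$ is large and $o(\cdot)$ refers to $k\to\infty$.

\begin{definition}
Let $P(q)=\sum_is_i$ and
$$\nu=k^{-\frac{m+1}{m-2}},\quad\nu'=\frac\nu{|\log\nu|}\quad\text{for }n\geq5,\qquad\qquad\nu=k^{-3},\quad\nu'=\nu|\log\nu|^2\quad\text{for }n=4 .$$
With $\bar\nu=\max\{\nu,\nu'\}$ we put
$$\mathcal B=\{q\in\mathcal Q:N\le3\nu,\ P\le3\nu'\},\qquad\mathcal B^+=\{q\in\mathcal B\cap\mathcal U:e\geq0\},$$
and we fix numbers $0<e_k=o(\nu)$.
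\end{definition}

By Lemma \ref{one} (i) we have $\bar\sigma\lesssim\bar\nu$ on $\mathcal B$. For $n=4$ this uses $\sum\eps_i^2|\log\eps_i|\lesssim N\log(k/N)$. From \eqref{energy} we then get
\begin{equation}\label{small}
e\lesssim\delta\lesssim\bar\sigma\lesssim\bar\nu\quad\text{on }\mathcal B^+ .
\end{equation}
In particular $\mathcal B^+$ is closed in $\mathcal Q$. So as long as $e\geq0$, a flow line in $\mathcal B$ cannot leave $\mathcal U$, and we only have to control $P$ and $N$. For $P$ we push the centres inwards.

\begin{lemma}\label{dirP}
If $q\in\mathcal B^+$ and $P\geq\nu'$, then $\sum_iX(x_i)\cdot\nabla_{x_i}e<-\nu$.
\end{lemma}
\begin{proof}
By H\"older's inequality $P^{m+1}\le(\sum s_i/d_i)^m\sum\eps_i^m$. Hence
$$\sum_is_i/d_i\geq(\nu')^{1+\frac1m}(3\nu)^{-\frac12},$$
and the quotient of the right hand side by $\bar\nu$ tends to infinity. Now apply Lemma \ref{inward} and \eqref{small}.
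\end{proof}

If $N$ is large compared to $e$, then by \eqref{energy} the interactions balance the self energies, and we wish to lower $e$ by enlarging the scales. A common dilation does not change the interaction within a tower, so the upper floors have to be dilated faster.

\begin{lemma}\label{dirN}
If $q\in\mathcal B^+$, $N\geq\nu$ and $e\le e_k$, then there are $\beta_i\in[1,4^k]$ with
$$\sum_i\beta_i\eps_i\partial_{\eps_i}e<-c\nu\qquad\text{and}\qquad\sum_i\beta_i\eps_i^2<C\nu .$$
\end{lemma}
\begin{proof}
Let $\eta=\frac1{2m(m+1)}$, $\kappa=\nu^{\eta/2}$ and $\varrho=\nu^{\frac2m-3\eta}$. Since $\eta<\gamma$, we have $\delta^\gamma\le\nu^\eta$ by \eqref{small}. Write $i\prec j$ if $T_{ij}>\nu^\eta E_{ij}$. In that case Lemma \ref{pair} (iii) gives $M_{ij}\lesssim\nu^{-\eta}\eps_i$, $\eps_{ij}\lesssim\bar\nu$ and $d_i\simeq d_j$. Thus
\begin{equation}\label{floor}
\eps_j\le\varrho\,\eps_i\quad\text{and}\quad s_j\le\varrho^ms_i\qquad\text{for }i\prec j .
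\end{equation}
Let $h_j\in\{0,\dots,k-1\}$ be the largest $h$ for which there is a chain $i_0\prec\dots\prec i_h=j$. We define
$$\beta^{(0)}=1,\qquad\beta^{(h+1)}=(1+\kappa)\beta^{(h)}+2,\qquad\beta_j=\beta^{(h_j)} .$$
Then $\beta^{(h)}\le4^h$, and $\beta^{(h)}=2h+1+o(1)$ for fixed $h$.

We multiply \eqref{scale} by $\beta_i$ and sum. Including its share of the error, a pair $\{i,j\}$ contributes at most
$$\Pi_{ij}=-\Big(\frac m2-C\nu^\eta\Big)(\beta_i+\beta_j)E_{ij}+m\beta_iT_{ij}+m\beta_jT_{ji}.$$
We claim that $\Pi_{ij}\le-m(1-C\kappa)E_{ij}$. If neither $i\prec j$ nor $j\prec i$, this follows from $\beta_i+\beta_j\geq2$. If $i\prec j$, then $j\not\prec i$, and by Lemma \ref{pair} (ii)
$$\Pi_{ij}\le-\frac m2(\beta_j-\beta_i)E_{ij}+C\kappa^2\beta_jE_{ij}.$$
The claim follows, since $\beta_j-\beta_i\geq\max\{2,\kappa\beta_j/2\}$. By \eqref{energy}, \eqref{small} and $e\le e_k$ all pairs together contribute at most
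$$-\frac m2(1-C\kappa)E\le-\frac m2\bar\sigma+o(\nu).$$
Therefore $\sum_i\beta_i\eps_i\partial_{\eps_i}e\le\sum_i\Theta_i+o(\nu)$, where
$$\Theta_i=\frac m2(\beta_i-1)\sigma_i-(1+o(1))c_1a(x_i)\beta_i\eps_i^2+C\nu^\eta\beta_i\sigma_i .$$
With $h_*=\max\{1,\frac{m-2}4\}$ there are three cases.
\begin{enumerate}
\item If $h_i=0$, then $\Theta_i\le-c\eps_i^2+C\nu^\eta\sigma_i$, and $\nu^\eta\bar\sigma=o(\nu)$.
\item If $0<h_i<h_*$, then $n\geq5$ and $4h_i\le m-3$, so $\beta_i\le\frac{m-1}2+o(1)$. By Lemma \ref{one} (ii) and $c_1=(\frac m2-1)c_0$
$$\Theta_i\le\Big(\beta_i-\frac m2+o(1)\Big)c_0a(x_i)\eps_i^2+Cs_i\le-c\eps_i^2+Cs_i,$$
and $P\le3\nu'=o(\nu)$.
\item If $h_i\geq h_*$, then \eqref{floor} and Lemma \ref{one} (i) give $\sigma_i\lesssim h_i\varrho^{2h_i}\bar\nu$, where the factor $h_i$ accounts for the logarithm for $n=4$. So the sum of $|\Theta_i|+\beta_i\eps_i^2$ over these indices is $O(k\varrho^{2h_*}\bar\nu)$. This is $o(\nu)$. Indeed for $n=4$ we have $k\varrho^2=\nu^{7/6}$, and for $n\geq5$
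$$k\varrho^{2h_*}\le\nu^{(m-2)\left(\frac1m-\frac1{m+1}-\frac{3\eta}2\right)}=\nu^{\frac{(m-2)\eta}2}.$$
\end{enumerate}
We conclude $\sum\beta_i\eps_i\partial_{\eps_i}e\le-cN+o(\nu)$ and $\sum\beta_i\eps_i^2\lesssim\nu$.
\end{proof}

\begin{proposition}\label{flow}
Let $e_*>0$ and suppose that $J$ has no non negative Palais--Smale sequence at a level in $[kS+e_*,kS+e_k]$. Then there is a continuous map
$$\Psi:\mathcal A=\{q\in\mathcal Q:N\le\nu,\ P\le\nu'\}\setminus\{q\in\mathcal U:e\geq e_k\}\longrightarrow\mathcal B$$
such that
\begin{enumerate}
\item $\Psi(q)=q$ if $q\notin\mathcal U$ or $e(q)\le2e_*$;
\item $e(\Psi(q))\le3e_*$ whenever $\Psi(q)\in\mathcal U$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mathcal O=\{q\in\mathcal U:N<3\nu,\ P<3\nu',\ e_*<e<e_k\}$. If all $D_i^\alpha e$ tended to zero along a sequence in $\mathcal O$, then so would all $c_i^\alpha$ by Lemma \ref{exp}. By \eqref{proj} the functions $u>0$ would form a Palais--Smale sequence. Hence $\max_{i,\alpha}|D_i^\alpha e|>\mu$ on $\mathcal O$ for some $\mu>0$, which may depend on $k$ and $e_*$.

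We cover $\mathcal O$ by three open sets. Near each of their points we choose a smooth vector field $\xi$ with $de(\xi)<-1$:
\begin{enumerate}
\item[(1)] on $\{P>\nu'\}$ the field $\nu^{-1}\sum X(x_i)\cdot\nabla_{x_i}$, cf.\ Lemma \ref{dirP};
\item[(2)] on $\{P<2\nu',\ N>\nu\}$ a field $(c\nu)^{-1}\sum\beta_i\eps_i\partial_{\eps_i}$ with constant $\beta_i$, cf.\ Lemma \ref{dirN};
\item[(3)] on $\{P<2\nu',\ N<2\nu\}$ one of the fields $\pm\mu^{-1}D_i^\alpha$.
\end{enumerate}
In (1) we have $dN(\xi)=0$. In (2) we may assume $dN(\xi)\le C_1$ with $C_1$ independent of $k$. We glue these fields by a partition of unity and multiply by $\omega(e)$, where $0\le\omega\le1$ is smooth, $\omega=0$ on $(-\infty,2e_*]$ and $\omega=1$ on $[3e_*,\infty)$. Since $\mathcal B^+$ is closed, extension by zero gives a locally Lipschitz vector field on the open set
$$\{N<3\nu,\ P<3\nu'\}\setminus\{q\in\mathcal U:e\geq e_k\}.$$

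Consider a non constant flow line starting in $\mathcal A$. Along it $e>2e_*$ and $\partial_te\le-\omega(e)$, so $\int\omega(e)\,dt\le e_k$. Where $P\geq2\nu'$ only the field (1) is active, and it does not decrease any $d_i$. So $P\le2\nu'$ for all times. Where $N\geq2\nu$ only (1) and (2) are active, so
$$N\le2\nu+C_1e_k<3\nu .$$
Moreover $|\partial_t\log\eps_i|\le C$ and $\partial_td_i\geq-C\eps_i\geq-Cd_i$, here with $C$ depending on $k$ and $\mu$. Hence the flow line exists for all positive times. Let $\Psi$ be the flow at time $e_k$. Then (i) is clear, and (ii) holds because $\partial_te\le-1$ as long as $e\geq3e_*$.
\end{proof}

\section{Existence of solutions}\label{s:end}
It remains to compare the reduced energy on the two linked sets of Section \ref{s:link}. With a large constant $\Lambda$ independent of $k$ let
$$\eps_+=\Lambda k^{-\frac m{m-2}}\ \text{ for }n\geq5,\qquad\eps_+=k^{-3}\ \text{ for }n=4,\qquad e_k=k\eps_+^2(\log k)^2 .$$
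Then indeed $e_k=o(\nu)$.

\begin{lemma}\label{upper}
For $k$ large and any $\eps_-$ the family $q_0$ of Definition \ref{family} lies in $\mathcal A$. Given $e_*>0$, for $\eps_-$ small enough every point of $q_0(\partial\mathcal C)\cap\mathcal U$ satisfies $e\le2e_*$.
\end{lemma}
\begin{proof}
The centres stay in the compact set $\iota(I^\ell)$. So $N=k\eps^2\le\nu$ and $P\lesssim k\eps^m=o(\nu')$. Moreover $\bar\sigma\lesssim k\eps^2$ for $n\geq5$, and $\bar\sigma\lesssim k\eps^2|\log\eps|$ for $n=4$. By \eqref{small} we have $e<e_k$ at all points of the family in $\mathcal U$, and $e\le2e_*$ at those with $\eps=\eps_-$ small. If two centres coincide, then $E_{ij}=\|w_i\|^2\simeq1$ and the point is not in $\mathcal U$.

Let $\eps=\eps_+$. All centres lie on the curve $\iota(y,\cdot)$, whose length is bounded. So at least $(k-1)/2$ pairs of consecutive centres have $M_{ij}\lesssim1/k$, and by Lemma \ref{pair} (i)
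$$E\gtrsim k(k\eps_+)^m .$$
The right hand side equals $\Lambda^{m-2}k\eps_+^2$ for $n\geq5$ and $k^3\eps_+^2$ for $n=4$. So $E\geq3\bar\sigma$, if first $\Lambda$ and then $k$ is large. If the point is in $\mathcal U$, then $e\le-\delta/4+C\delta^{1+\gamma}<0$ by \eqref{energy}.
\end{proof}

\begin{lemma}\label{lower}
For every large $k$ there are $0<\nu_*<k\eps_+^2$ and $e_*>0$ such that every $q\in\mathcal B$ satisfying \eqref{sep} lies in $\mathcal U$ and has $e(q)\geq4e_*$.
\end{lemma}
\begin{proof}
By Lemma \ref{pair} (i) we have $E\le C(k)\nu_*^{m/2}$. By Lemma \ref{one} (i) we have $\bar\sigma\gtrsim\nu_*$. For $n=4$ even $\sigma_i\gtrsim\eps_i^2(d_i^{-2}+\log(d_i/\eps_i))\gtrsim\eps_i^2|\log\eps_i|$, so $\bar\sigma\gtrsim\nu_*|\log\nu_*|$. In all dimensions $E\le\bar\sigma/2$ for $\nu_*$ small. Then $\delta\lesssim\bar\sigma\lesssim\bar\nu$, so $q\in\mathcal U$, and \eqref{energy} gives $e\geq\bar\sigma/8\gtrsim\nu_*$.
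\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a large $k$. Take $\nu_*$ and $e_*$ from Lemma \ref{lower}, and then $\eps_-$ as in Lemma \ref{upper} with $k\eps_-^2<\nu_*$. Suppose that the hypothesis of Proposition \ref{flow} holds. Then $q_1=\Psi\circ q_0$ takes values in $\mathcal B$ and agrees with $q_0$ on $\partial\mathcal C$. By Lemma \ref{link} some point of $q_1(\mathcal C)$ satisfies \eqref{sep}. By Lemma \ref{lower} this point lies in $\mathcal U$ and has $e\geq4e_*$, contradicting Proposition \ref{flow} (ii).

Hence there is a non negative Palais--Smale sequence at a level $kS+e'$ with $0<e_*\le e'\le e_k$. The proof of Proposition \ref{flow} only uses sequences of functions $u$ from Proposition \ref{red} with $q\in\mathcal B$, so we may take the sequence of this form. By Proposition \ref{struwe} it has a weak limit $u_k\geq0$ which is a critical point of $J$ with
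$$J(u_k)\in e'+S\Z .$$
As $e_k\to0$, we have $0<\operatorname{dist}(J(u_k),S\Z)\le e_k$. So $u_k\neq0$, and $u_k$ solves \eqref{eq} by elliptic regularity and the maximum principle. The energies $J(u_k)$ take infinitely many values. Finally $u\le2\sum U_i$ gives
$$\|u_k\|_{L^1}\lesssim\sup_{\mathcal B}\sum_i\eps_i^{m/2}\le(3k\nu)^{\frac12}\longrightarrow0 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (i) combines Theorem \ref{old} (i) and Theorem \ref{main}. Coercivity is necessary, as one sees by testing \eqref{eq} with the first eigenfunction of $L$. For (ii) we use the ball model. By conformal covariance $v$ solves $-\Delta_{\mathbb H^n}v=v^p$ if and only if $u=(\frac2{1-|x|^2})^{m/2}v$ solves $Lu=u^p$ with $a=nm(1-|x|^2)^{-2}>0$.
\end{proof}

We close with a comment on the case $a\equiv0$, which we do not reach. Lemma \ref{link} does not involve the potential. Its positivity enters through the term of order $\eps^2$ in the self energy, which in Lemma \ref{lower} dominates the interactions at small scales and in Lemma \ref{dirN} provides the descent. For $a\equiv0$ the self energies and the interactions are both of order $\eps^{n-2}$, and both arguments fail. Whether the pure critical equation is solvable on every acyclic, non contractible domain of Euclidean space is therefore not decided here.

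\end{document}
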